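\documentclass[journal,letterpaper,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\h}{^{\mathrm{H}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\op}[1]{\lVert #1\rVert_{\mathrm{op}}}
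\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{Character-Polynomial Walks: Explicit Analog Subspace Codes with Nearly Optimal Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit codes of $m$-dimensional subspaces of $\C^n$, for all $m\le n/2$, with normalized minimum distance at least $1-(\sqrt{m/n}+\epsilon)^2$. They carry $m\floor{n\epsilon^2/\Phi}$ bits, where $\Phi=\exp(O((\ln\ln(1/\epsilon))^4))$. For small $\epsilon$, no code with this distance carries more than $O((mn\epsilon^2+1)\ln(1/\epsilon))$ bits. At a fixed distance, the character-polynomial codes of Soleymani and Mahdavifar carry $O(\sqrt{n/m}\,\ln n)$ bits. Our main tool is a method of bias amplification that replaces expander steps by characters of quadratic polynomials. It also gives explicit $\epsilon$-balanced binary linear codes of rate $\epsilon^2/\Phi$. In the constructions of Ta-Shma and of Cohen and Cohen, the corresponding overhead is exponential in a power of $\ln(1/\epsilon)$.
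\end{abstract}

\section{Introduction}

A wireless network whose relays amplify and forward applies an unknown linear map to the transmitted blocks. The receiver can then rely only on the span of these blocks, so information has to be carried by subspaces. Soleymani and Mahdavifar \cite{SM} modeled this setting by the analog operator channel, a counterpart of the channel in \cite{KK}. They showed that the minimum distance of a code governs the number of subspace errors and erasures it corrects. The design problem is therefore to pack many $m$-dimensional subspaces of $\C^n$ in a way that allows efficient encoding.

The main construction in \cite{SM} is the family of character-polynomial (CP) codes. For a prime $n$ and $k<n$, it gives $n^{k-1}\floor{n/m}$ subspaces with normalized minimum distance
\begin{equation}\label{cp}
\delta\ge 1-m(k-1)^2/n .
\end{equation}
At a fixed $\delta$ this amounts to $O(\sqrt{n/m}\,\ln n)$ bits, whereas random codes carry on the order of $mn$ bits.

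In this paper we close most of this gap, for all $m\le n/2$. Theorem~\ref{main} gives explicit codes with
\[
\delta\ge 1-\Bigl(\sqrt{\tfrac mn}+\epsilon\Bigr)^2,\qquad
\log_2|\cC|=m\Bigl\lfloor\frac{n\epsilon^2}{\Phi(\epsilon)}\Bigr\rfloor ,
\]
where, for an absolute constant $C$,
\begin{equation}\label{Phi}
\Phi(\epsilon)=\exp\bigl(C(\ln\ln(16/\epsilon))^4\bigr).
\end{equation}
For small $\epsilon$, Theorem~\ref{upper} shows that the number of bits is optimal up to a factor $O(\Phi(\epsilon)\ln(1/\epsilon))$ whenever it is nonzero. The result is new already for $m=1$. There the best explicit codes come from $\epsilon$-balanced binary codes, and Theorem~\ref{binary} improves the known rate of such codes.

The improvement comes from a new way to amplify bias. A walk on an expander loses a constant factor at every step, even if the expander is Ramanujan. A character of a nondegenerate bilinear form loses nothing. We arrange such forms in a hierarchy, so that the lower levels cannot disturb the higher ones, and the loss is paid once per level. The number of levels is only $O(\ln\ln(1/\epsilon))$.

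One would like to replace $\Phi$ by a constant, which would match random codes up to a constant factor. We do not achieve this.

Section~\ref{sec:pre} fixes the notation and reviews earlier work. Section~\ref{sec:amp} develops the amplification method, and Section~\ref{sec:codes} uses it to construct the codes. Section~\ref{sec:end} lists the questions that remain. Three auxiliary lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation Convention}

We write $[n]=\{1,\dots,n\}$, $\log=\log_2$ and $\mathrm{e}(x)=\exp(2\pi\mathrm{i}x)$. The symbol $\E$ denotes a uniform average. On a finite field of characteristic two, $\Tr$ is the absolute trace and $\chi(x)=(-1)^{\Tr x}$.

A $p\times p$ matrix $\bF$ is given the \emph{normalized} Frobenius norm, $\norm{\bF}^2=\tr(\bF\bF\h)/p$. A function $\psi$ from a finite set to a Hilbert space is given the norm $\norm{\psi}^2=\E_x\norm{\psi(x)}^2$. The operator norm is $\op{\cdot}$.

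Throughout, $\cA$ is an alphabet of $32$ letters. Suppose that a unitary operator $f_v$ on a Hilbert space $\cH$ is assigned to each $v\in\cA$. For a word $\omega=v_1\cdots v_l$ we put $f_\omega=f_{v_1}\cdots f_{v_l}$. We call $f$ \emph{$c$-contracting} if $\op{\E_v f_v}\le 1-c$.

\subsection{Analog subspace codes}

Let $G_{m,n}(\C)$ be the set of $m$-dimensional subspaces of $\C^n$. Each is the row space of an $m\times n$ matrix with orthonormal rows. The normalized minimum distance of a code $\cC\subseteq G_{m,n}(\C)$, as defined in \cite{SM}, equals
\[
\delta=1-\max\norm{\bX\bY\h}^2,
\]
where $\bX,\bY$ range over such matrices for distinct codewords. We call $1-\delta$ the \emph{overlap} of $\cC$.

\begin{definition}
A code with $2^K$ codewords is \emph{explicit} if a deterministic algorithm, given the parameters and a message $w\in\F_2^K$, computes the matrix $\bX(w)$ of the codeword to $b$ bits of precision in time polynomial in $n$ and $b$.
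\end{definition}

\subsection{Related prior work}

A code with more than $n^2$ codewords has overlap at least $m/n$. This is the orthoplex bound, in the complex form of the argument in \cite{CHS}. For fixed $m$ and $n\to\infty$, Barg and Nogin \cite{BN} proved that codes with $\ln|\cC|\ge(1-o(1))mn\ln(1/\delta)$ exist. Their argument gives no encoder. The algebraic packings in \cite{CHRSS,AC} and the CP codes are explicit but much smaller. Later work on CP codes treats their decoding \cite{RM} and their exact cardinality \cite{MR}. Pisier \cite{Pis} proved the existence of $\exp(\Omega(p^2))$ mutually separated quantum expanders in dimension $p$. Lemma~\ref{base} below is an explicit statement of this kind, and it uses his idea that expansion strengthens separation.

A binary linear code is \emph{$\epsilon$-balanced} if its nonzero words have relative weight between $(1-\epsilon)/2$ and $(1+\epsilon)/2$. Such a code gives a packing of lines with overlap at most $\epsilon^2$. Random codes have rate $\Omega(\epsilon^2)$. Building on the expander walks of Rozenman and Wigderson, Ta-Shma \cite{TS} reached this rate explicitly up to an overhead $\exp((\ln(1/\epsilon))^{2/3+o(1)})$. Cohen and Cohen \cite{CC} reduced the overhead by reusing the registers of the walk according to a Gray code. To our knowledge their bound, $\exp((\ln(1/\epsilon))^{1/2+o(1)})$, is the best previous one. They identify the spectral limits of expanders as the remaining barrier. A simpler construction with a larger overhead appears in \cite{HMZ}, and \cite{JMRW} extends Ta-Shma's amplification to operators.

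We take the registers from \cite{TS}, the schedule for reusing them from \cite{CC}, and the operator viewpoint from \cite{JMRW}. The new ingredient is the rule by which the registers are updated. It rests on linearized Reed--Solomon codes \cite{MP}.

\section{Bias Amplification by\\ Character-Polynomial Walks}\label{sec:amp}

In this section we turn a constant spectral gap into a list of $2^k$ words whose average has norm close to $2^{-k/2}$. Fix $c\in(0,1)$ and an integer $s\ge1$, and put
\begin{gather*}
q=2^s,\qquad \kappa=5\lceil 2s/c\rceil,\qquad Q=q^\kappa,\\
V=\F_Q^{\kappa},\qquad \Psi=(4Q)^{4s}|V|^s .
\end{gather*}
Note that $\log\Psi=O_c(s^4)$. Since $|V|=2^{s\kappa^2}$, we may identify $V$ with the set of words of length $s\kappa^2/5$. If $f$ is $c$-contracting, then
\begin{equation}\label{pay}
\op{\E_{y\in V}f_y}\le(1-c)^{s\kappa^2/5}\le2^{-2s^2\kappa}\le(4Q)^{-s}.
\end{equation}

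\subsection{Bilinear forms of large total rank}

The first lemma is the standard bound for a Hadamard kernel.

\begin{lemma}\label{had}
Let $\beta(x,x')$ be an $\F_2$-bilinear form of rank $\rho$, and let $\psi(x)$ take values in a Hilbert space. Then
\[
\E_{x'}\norm{\E_x(-1)^{\beta(x,x')}\psi(x)}^2\le2^{-\rho}\norm{\psi}^2 .
\]
\end{lemma}
\begin{IEEEproof}
The inner average is a Fourier coefficient of $\psi$. As $x'$ varies, its frequency is uniform on a set of size $2^\rho$. The claim follows from Parseval's identity.
\end{IEEEproof}

Let $\lambda$ generate $\F_Q^*$. For $i\in[q-1]$ define $g_i:\F_Q^2\to V$ by
\[
g_i(x,x')=\Bigl(\lambda^{i(q^l-1)/(q-1)}\,x\,(x')^{q^l}\Bigr)_{l=0}^{\kappa-1}.
\]
The next lemma is the sum-rank distance property of linearized Reed--Solomon codes \cite{MP}. We include a proof.

\begin{lemma}\label{rank}
Let $\xi\in V$ be nonzero, and let $\rho_i$ be the rank of the $\F_2$-bilinear form $\Tr(\xi\cdot g_i(x,x'))$. Then $\prod_{i=1}^t2^{-\rho_i}\le Q^{1-t}$ for all $t\le q-1$.
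\end{lemma}
\begin{IEEEproof}
Write $\xi\cdot g_i(x,x')=xL_i(x')$, where $L_i$ is an $\F_q$-linear map on $\F_Q$. Then $2^{-\rho_i}=|\ker L_i|/Q$. In an algebraic closure, choose $\gamma_i$ with $\gamma_i^{q-1}=\lambda^i$, and let $L(X)=\sum_l\xi_lX^{q^l}$. For $x\in\F_Q$ we have
\[
L(\gamma_ix)=\gamma_iL_i(x),\qquad(\gamma_ix)^Q=\lambda^{i(Q-1)/(q-1)}\gamma_ix .
\]
By the first identity, $\gamma_i\ker L_i$ consists of roots of $L$. By the second, these spaces lie in eigenspaces of the $\F_q$-linear map $X\mapsto X^Q$, for distinct eigenvalues in $\F_q^*$. Their sum is therefore direct, and $\prod_i|\ker L_i|\le\deg L\le Q$.
\end{IEEEproof}

\subsection{The walk}

Let $\cK$ be the space of functions $\psi:V^s\to\cH$. The coordinates of $z=(z_1,\dots,z_s)\in V^s$ are called \emph{registers}. Define unitary operators on $\cK$ by
\begin{align*}
(S_j(y)\psi)(z)&=\psi(z_1,\dots,z_j+y,\dots,z_s),\\
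(M_j\psi)(z)&=f_{z_j}\psi(z).
\end{align*}
Let $x_1,x_2,\dots$ be independent uniform elements of $\F_Q$, called \emph{seeds}. We write $\E_{\le i}$ for the average over $x_1,\dots,x_i$.

\begin{definition}\label{walkdef}
Let $0\le j\le s\le a\le b$ with $b-a\le2^{j+1}-2$. If $b-a\le1$, put $W_j(a,b)=I$. Otherwise let $e=\floor{(a+b)/2}$ and
\[
W_j(a,b)=H_j(e,b)\,M_j\,H_j(a,e),
\]
where, for $a'<b'$,
\[
H_j(a',b')=S_j\Bigl(\sum_{i=a'+1}^{b'}g_{i-a'}(x_i,x_{i-j})\Bigr)W_{j-1}(a',b'-1).
\]
\end{definition}

Both halves have length between $1$ and $2^j-1\le q-1$, so the definition makes sense. The following properties hold by induction, since $S_j(y)$ commutes with all operators that involve only other registers.

\begin{itemize}
\item[(P1)] $W_j(a,b)$ involves only the first $j$ registers. It is a product $u_b\cdots u_{a+1}$ of unitary operators on these registers and $\cH$, where $u_i$ depends only on $x_{i-j},\dots,x_i$.
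\item[(P2)] There are words $\omega(x,z)$, not depending on $f$, such that $(W_j(a,b)\psi)(z)=f_{\omega(x,z)}\psi$ for every constant function $\psi$.
\end{itemize}

The point of the definition is that register $j$ couples seeds at distance $j$, while all lower levels couple seeds at smaller distances.

\begin{theorem}\label{walk}
Let $f$ be $c$-contracting, and let $\psi$ be a $\cK$-valued function of $x_1,\dots,x_a$. Then
\[
\norm{\E_{\le b-j}\,W_j(a,b)\psi}\le(4Q)^j\,Q^{-(b-a)/2}\norm{\psi}.
\]
\end{theorem}
\begin{IEEEproof}
If $b-a\le1$, the factor on the right is at least $1$ and the claim is trivial. This covers $j=0$. Assume now that $b-a\ge2$ and that the theorem holds for $j-1$. Put $\nu=(4Q)^{j-1}$ and
\[
\mathsf H_1=\E_{\le e-j}H_j(a,e),\qquad\mathsf H_2=\E_{\le b-j}H_j(e,b).
\]
We regard $\mathsf H_1$ as an operator from functions of $x_1,\dots,x_a$ to functions of $x_1,\dots,x_e$, and $\mathsf H_2$ as an operator on the latter functions. Since $H_j(e,b)M_j$ does not depend on $x_1,\dots,x_{e-j}$, we have
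\begin{equation}\label{split}
\E_{\le b-j}W_j(a,b)=\mathsf H_2M_j\mathsf H_1 .
\end{equation}

For $\xi\in V$, let $\cK_\xi$ be the subspace on which each $S_j(y)$ acts as the scalar $\chi(\xi\cdot y)$. These subspaces decompose $\cK$ orthogonally. By (P1), $\mathsf H_1$ and $\mathsf H_2$ preserve this decomposition. Let $P$ be the projection onto $\cK_0$.

On $\cK_0$ the shift is trivial, and
\[
\mathsf H_1=\E_{\le(e-1)-(j-1)}W_{j-1}(a,e-1).
\]
The induction hypothesis gives
\begin{equation}\label{zero}
\op{\mathsf H_1P}\le\nu\,Q^{(1-(e-a))/2}.
\end{equation}

Next let $\psi$ take values in $\cK_\xi$ with $\xi\ne0$. Factor $W_{j-1}(a,e-1)=u_{e-1}\cdots u_{a+1}$ as in (P1), and let $u_e=I$. Define $\psi_a=\E_{\le a-j}\psi$ and, for $a<i\le e$,
\[
\psi_i=u_i\,\E_{x_{i-j}}\bigl[\chi(\xi\cdot g_{i-a}(x_i,x_{i-j}))\,\psi_{i-1}\bigr].
\]
The seed $x_{i-j}$ occurs neither in $u_i$ nor in any later factor or character. Hence $\psi_e=\mathsf H_1\psi$. The function $\psi_{i-1}$ does not depend on $x_i$, and $u_i$ is unitary. Lemma~\ref{had}, applied with the other seeds fixed, gives $\norm{\psi_i}^2\le2^{-\rho_{i-a}}\norm{\psi_{i-1}}^2$. By Lemma~\ref{rank} and the orthogonality of the spaces $\cK_\xi$,
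\begin{equation}\label{nonzero}
\op{\mathsf H_1(I-P)}\le Q^{(1-(e-a))/2}.
\end{equation}

The bounds \eqref{zero} and \eqref{nonzero} hold for $\mathsf H_2$ with $b-e$ in place of $e-a$. Moreover, $PM_jP=(\E_yf_y)P$ has norm at most $1/\nu$ by \eqref{pay}. Insert $P+(I-P)$ on both sides of $M_j$ in \eqref{split}. The four resulting terms have total norm at most
\[
\bigl(\nu^{-1}\nu^2+2\nu+1\bigr)Q^{1-(b-a)/2}\le4Q\nu\,Q^{-(b-a)/2},
\]
as required.
\end{IEEEproof}

Taking $\psi$ independent of the seeds and averaging over all of them, we obtain for $0\le t\le2^s$
\begin{equation}\label{mean}
\op{\E\,W_s(s,s+t)}^2\le(4Q)^{2s}Q^{-t}.
\end{equation}

\begin{theorem}\label{amp}
For $1\le k\le2^s$, one can compute in time polynomial in $2^k\Psi$ a list $\Omega_k$ of $2^k$ words such that every $c$-contracting $f$ satisfies
\[
\op{\E_{\omega\in\Omega_k}f_\omega}^2\le\Psi\,2^{-k}.
\]
\end{theorem}
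\begin{IEEEproof}
If $2^k<|V|^sQ^s$, the bound exceeds $1$ and empty words suffice. Otherwise, let $t$ be the largest integer with $|V|^sQ^{s+t}\le2^k$. List the words $\omega(x,z)$ of $W_s(s,s+t)$ for all $x\in\F_Q^{s+t}$ and $z\in V^s$. Their number is a power of two, so the list can be repeated to have length $2^k$. By (P2) and \eqref{mean}, the squared norm of the average is at most
\[
(4Q)^{2s}Q^{-t}\le(4Q)^{2s}|V|^sQ^{s+1}2^{-k}\le\Psi2^{-k}.
\]
Each word has at most $ts\kappa^2$ letters and is computed by following Definition~\ref{walkdef}.
\end{IEEEproof}

\section{Constructions of Analog Subspace Codes}\label{sec:codes}

We first encode messages into contracting families of operators. We then apply Section~\ref{sec:amp} to binary codes and to subspaces of all dimensions.

\subsection{A base family}

Suppose that each $v\in\cA$ is assigned a permutation $\pi_v$ of $[N]$ and unitary $p\times p$ matrices $\bU_v(w,u)$, for messages $w$ and $u\in[N]$. Let $\cH$ be the space of functions $\bF:[N]\to\C^{p\times p}$. A pair of messages $w,w'$ defines the unitary operators
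\begin{equation}\label{pair}
(f_v\bF)(u)=\bU_v(w,u)\,\bF(\pi_v(u))\,\bU_v(w',u)\h .
\end{equation}
Products of such operators have the same form. Hence each word $\omega$ determines unitary matrices $\bU_\omega(w,u)$ with
\begin{equation}\label{word}
(f_\omega\bI)(u)=\bU_\omega(w,u)\bU_\omega(w',u)\h .
\end{equation}

\begin{lemma}\label{base}
There is an absolute constant $c\in(0,1)$ with the following property. For every $p\ge1$ and every perfect square $N$, there is an assignment as above, computable in time polynomial in $Np$, for messages of $\floor{cNp^2}$ bits, such that \eqref{pair} is $c$-contracting whenever $w\ne w'$.
\end{lemma}
\begin{IEEEproof}
By \cite{Jus} and padding, there are constants $c_1,\delta_0>0$ and explicit binary linear codes of every length $n_0$, with dimension $\floor{c_1n_0}$ and relative distance at least $\delta_0$. Take $n_0=Np^2$ and $c\le c_1$, and write the codeword of $w$ as signs $\varsigma_{u,i,j}(w)$. Choose a prime $\wp\in[p,2p]$. For $\sigma\in\F_\wp$ let
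\[
\bA_\sigma(w,u)=p^{-1/2}\bigl[\varsigma_{u,i,j}(w)\,\mathrm{e}(\sigma ij/\wp)\bigr]_{i,j\in[p]}.
\]
The quantity $\norm{\bA_\sigma\bA_\sigma\h}^2$ is a sum of terms
\[
\pm p^{-3}\,\mathrm{e}\bigl(\sigma(i-i')(j-j')/\wp\bigr).
\]
Averaging over $\sigma$ leaves only those with $i=i'$ or $j=j'$, so the average is less than $2$. By approximate evaluation we can thus select $\sigma(w)$ such that $\bA=\bA_{\sigma(w)}$ satisfies $\E_u\norm{\bA\bA\h}^2\le3$. For $p=1$ we select $\sigma(w)=0$.

Write $\bA=\bA^{(1)}+\mathrm{i}\bA^{(2)}$ with Hermitian parts. The triangle inequality for the Schatten $4$-norm gives $\E_u\norm{(\bA^{(l)})^2}^2\le3$ for $l=1,2$. Let $\tau=\sqrt{\delta_0}/2$. Three \emph{data letters} have $\pi_v=\mathrm{id}$ and the matrices
\[
\exp(\mathrm{i}\tau\bA^{(1)}),\qquad\exp(\mathrm{i}\tau\bA^{(2)}),\qquad\bD_{\sigma(w)} .
\]
Here the $\bD_\sigma$ are distinct members of the $p^2$ pairwise orthogonal shift-and-phase unitaries. There are enough of them, since $\wp\le p^2$ for $p\ge2$.

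We claim that for $w\ne w'$ some data letter satisfies
\begin{equation}\label{sep}
\norm{\bU_v(w,\cdot)-\bU_v(w',\cdot)}\ge\delta_0/4 .
\end{equation}
If $\sigma(w)\ne\sigma(w')$, the third letter gives distance $\sqrt2$. Otherwise $\norm{\bA(w,\cdot)-\bA(w',\cdot)}^2\ge4\delta_0$, so one pair of Hermitian parts is at distance at least $\sqrt{2\delta_0}$. Since $|e^{\mathrm{i}y}-1-\mathrm{i}y|\le y^2/2$ for real $y$, their exponentials are at distance at least $\tau\sqrt{2\delta_0}-\sqrt3\,\tau^2\ge\delta_0/4$.

Eight further letters are the permutations of Lemma~\ref{exp}(a), with $\bU_v=\bI$. At most ten are the fixed matrices of Lemma~\ref{exp}(b), with $\pi_v=\mathrm{id}$. The remaining letters act as the identity.

Let $\norm{\bF}=1$ and $\eta=\max_v\norm{f_v\bF-\bF}$. By Lemma~\ref{exp}, $\bF$ is within $9\eta$ of its average over $u$, and this average is within $25\eta$ of a scalar matrix $\gamma\bI$. Thus $|\gamma|\ge1-34\eta$, and every $f_v$ moves $\gamma\bI$ by at most $69\eta$. By \eqref{sep} we get $(1-34\eta)\delta_0/4\le69\eta$, so $\eta$ is at least an absolute constant. Finally, one letter is the identity, so
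\[
1-\norm{\E_vf_v\bF}^2=\tfrac12\E_{v,v'}\norm{f_v\bF-f_{v'}\bF}^2\ge\eta^2/32^2 .
\]
This proves the lemma for a small enough $c$.
\end{IEEEproof}

From now on $c$ is this constant. Given $\epsilon\in(0,1)$, let $s$ be the least positive integer with
\begin{equation}\label{choices}
2^{2^s}\ge16\Psi^2/\epsilon^2 .
\end{equation}
Since $\log\Psi=O(s^4)$, we have $s=O(\ln\ln(16/\epsilon))$. We fix $C$ in \eqref{Phi} so large that
\begin{equation}\label{large}
\Phi(\epsilon)\ge2^{15}\Psi^7/c .
\end{equation}
Let $D$ be the least power of two with $D\ge\Psi/\epsilon^2$. By \eqref{choices} and Theorem~\ref{amp}, there is a list $\Omega$ of $D\le2\Psi/\epsilon^2$ words such that
\begin{equation}\label{list}
\op{\E_{\omega\in\Omega}f_\omega}\le\epsilon\quad\text{for every $c$-contracting $f$.}
\end{equation}

\subsection{Balanced binary codes}

\begin{theorem}\label{binary}
For all $K\ge1$ and $\epsilon\in(0,1)$, there is an $\epsilon$-balanced binary linear code of dimension $K$ and length at most $K\Phi(\epsilon)/\epsilon^2$. Its generator matrix is computable in time polynomial in $K/\epsilon$.
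\end{theorem}
\begin{IEEEproof}
Choose a perfect square $N$ with $K/c\le N\le8K/c$, and encode $w$ by the linear code of length $N$ used in Lemma~\ref{base}. Let $\cH$ be the space of scalar functions on $[N]$. One letter multiplies by the signs of the codeword, eight letters are the permutations of Lemma~\ref{exp}(a), and the others act as the identity. For $w\ne0$, the first letter moves the constant function $1$ by at least $2\sqrt{\delta_0}$. The last paragraph of the proof of Lemma~\ref{base} then shows that $f$ is $c$-contracting.

For each $(\omega,u)\in\Omega\times[N]$ we have $(f_\omega1)(u)=(-1)^{L_{\omega,u}(w)}$, where $L_{\omega,u}$ is a linear form. These $ND\le K\Phi(\epsilon)/\epsilon^2$ forms are the coordinates of the code. By \eqref{list}, $|\E_{\omega,u}(-1)^{L_{\omega,u}(w)}|\le\epsilon$ for $w\ne0$.
\end{IEEEproof}

\subsection{Codes near the orthoplex bound}

Placing the matrices $\bU_\omega$ side by side gives a good code when $n/m\ge D$. For smaller ratios the overlap must be close to $m/n$, and the factor $\Psi$ cannot be afforded in it. We move this factor into the codeword dimension by adding one more level above the walk.

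Let $3\le h,\ell\le2^s$ and $2p\le p'\le6p$ be integers, and put
\begin{gather*}
d=2^h,\qquad r=2^\ell,\\
\Lambda=(s+1)\log Q,\qquad B=|V|^s2^\Lambda\le\Psi .
\end{gather*}
We use Lemma~\ref{base} with $N=1$, and we index the list $\Omega_h$ as $(\omega_y)_{y\in\F_d}$. Let $\bT_0,\dots,\bT_7$ be the $p'\times p$ isometries of Lemma~\ref{frame}. By \cite{WF}, $\C^d$ has explicit orthonormal bases $(\be_{\alpha,y})_{y\in\F_d}$, for $\alpha\in\F_d$, with $|\be_{\alpha,y}\h\be_{\alpha',y'}|^2=1/d$ whenever $\alpha\ne\alpha'$.

Consider a string $(a,b)\in\F_2^\ell\times\F_2^\Lambda$, with positions numbered from $1$. The last three bits of $a$ define an index $j(a)\in\{0,\dots,7\}$. Its other bits are read as $\floor{(\ell-3)/\log Q}$ consecutive seeds. If this number is $s+t$ with $t\ge0$, put $W(a)=W_s(s,s+t)$. Otherwise put $W(a)=I$. Let $\omega(a,z)$ be the words given by (P2). In both cases, using \eqref{mean} in the first,
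\begin{equation}\label{Wa}
\op{\E_aW(a)}^2\le8(4Q)^{2s}Q^{s+1}/r\le\Psi/r .
\end{equation}

Cut $a$ at positions $0=\ell_0<\ell_1<\dots<\ell_{k+1}=\ell$ into blocks $\alpha_0,\dots,\alpha_k$. The first has at most $h$ bits and the others have exactly $h$. For $0\le i<k$, let $\beta_i$ consist of the $h$ bits of $(a,b)$ at the positions in $(\ell_{i+1}+\Lambda,\ell_{i+2}+\Lambda]$. Regard all blocks as elements of $\F_d$, padding $\alpha_0$ with zeros, and let
\[
g(a,b)=\sum_{i<k}\alpha_i\beta_i .
\]

\begin{definition}\label{codedef}
For $z\in V^s$ and $b\in\F_2^\Lambda$, let $\bX_{z,b}(w)$ be the $dp'\times rdp$ matrix whose block columns, indexed by $(a,y)\in\F_2^\ell\times\F_d$, are
\[
\sqrt{\frac{p'}{pr}}\;\be_{\alpha_k,\,y+g(a,b)}\otimes\bT_{j(a)}\bU_{\omega(a,z)}(w)\bU_{\omega_y}(w).
\]
Let $\bX(w)$ be block diagonal with these $B$ blocks.
\end{definition}

\begin{lemma}\label{near}
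The matrices $\bX(w)$, for messages of $\floor{cp^2}$ bits, are of size $m'\times n'$ with $m'=p'dB$ and $n'=prdB$. Their rows are orthonormal, and for $w\ne w'$
\[
\norm{\bX(w)\bX(w')\h}^2\le\frac{m'}{n'}\Bigl(1+\frac{\Psi^2}{d}\Bigr).
\]
\end{lemma}
\begin{IEEEproof}
Summing first over $y$ gives
\[
\bX_{z,b}(w)\bX_{z,b}(w)\h=\frac{p'}{p}\,\bI\otimes\E_j\bT_j\bT_j\h=\bI .
\]
Now let $w\ne w'$, with $f$ as in \eqref{pair}. For $\xi\in\F_d$ put
\[
\bZ_{\alpha,\xi}=\sum_y\chi(\xi y)\be_{\alpha,y}\be_{\alpha,y}\h,\qquad
\psi_\xi=\E_y\chi(\xi y)f_{\omega_y}\bI .
\]
We have $\bZ_{\alpha,0}=\bI$. The matrices $\bZ_{\alpha,\xi}$ with $\xi\ne0$, together with $\bI$, are orthonormal because the bases are mutually unbiased. Parseval's identity and Theorem~\ref{amp} give
\begin{equation}\label{psi}
\sum_\xi\norm{\psi_\xi}^2=1,\qquad\norm{\psi_0}^2\le\Psi/d .
\end{equation}
Regard $\psi_\xi$ as a constant element of $\cK$. By \eqref{word}, (P2) and Fourier inversion, $\bX_{z,b}(w)\bX_{z,b}(w')\h$ equals
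\[
\frac{p'}{p}\sum_\xi\E_a\,\chi(\xi g(a,b))\,\bZ_{\alpha_k,\xi}\otimes\bT_{j(a)}(W(a)\psi_\xi)(z)\bT_{j(a)}\h .
\]
The terms for distinct $\xi$ are orthogonal. We bound their squared norms, averaged over $z$ and $b$, using $\norm{\bT_j\bF\bT_j\h}^2=(p/p')\norm{\bF}^2$.

The index $j(a)$ is independent of $W(a)$. By convexity, \eqref{Wa} and \eqref{psi}, the term $\xi=0$ contributes at most
\begin{equation}\label{t0}
\frac{p'}{p}\norm{\E_aW(a)\psi_0}^2\le\frac{p'}{pr}\cdot\frac{\Psi^2}{d}.
\end{equation}

Let $\xi\ne0$. The parts belonging to the $2^{\ell-\ell_k}$ values of $\alpha_k$ are orthogonal, and $\alpha_k$ determines $j(a)$. Hence this term contributes
\begin{equation}\label{t1}
\frac{p'}{p}\,2^{-(\ell-\ell_k)}\norm{\phi_k}^2,
\end{equation}
where $\phi_k$ is the average of $\chi(\xi g(a,b))W(a)\psi_\xi$ over $\alpha_0,\dots,\alpha_{k-1}$.

By (P1), $W(a)$ is a product of unitary factors, each depending on a window of at most $\Lambda$ consecutive bits. Group them as $W(a)=W^{(k)}\cdots W^{(0)}$. The windows in $W^{(0)}$ end at or before $\ell_1+\Lambda$, and for $i\ge1$ those in $W^{(i)}$ end in $(\ell_i+\Lambda,\ell_{i+1}+\Lambda]$. Then $W^{(i)}$ depends only on the positions in $(\ell_i,\ell_{i+1}+\Lambda]$. It follows that $\phi_k$ is given by the recursion
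\[
\phi_0=W^{(0)}\psi_\xi,\qquad\phi_{i+1}=W^{(i+1)}\,\E_{\alpha_i}\bigl[\chi(\xi\alpha_i\beta_i)\phi_i\bigr].
\]
Here $\phi_i$ depends only on the positions in $(\ell_i,\ell_{i+1}+\Lambda]$, and so not on $\beta_i$. The form $\Tr(\xi\alpha_i\beta_i)$ has rank $\ell_{i+1}-\ell_i$. Lemma~\ref{had} therefore gives $\norm{\phi_k}^2\le2^{-\ell_k}\norm{\psi_\xi}^2$.

By \eqref{psi}, the contributions \eqref{t1} sum to at most $p'/(pr)=m'/n'$. Adding \eqref{t0} completes the proof.
\end{IEEEproof}

\subsection{The trade-off between rate and distance}

\begin{theorem}\label{main}
Let $1\le m\le n/2$ and $0<\epsilon<1-\sqrt{m/n}$. There is an explicit code $\cC\subseteq G_{m,n}(\C)$ with
\[
\log|\cC|=m\Bigl\lfloor\frac{n\epsilon^2}{\Phi(\epsilon)}\Bigr\rfloor,\qquad
\delta\ge1-\Bigl(\sqrt{\tfrac mn}+\epsilon\Bigr)^2 .
\]
\end{theorem}
\begin{IEEEproof}
We may assume that $n\epsilon^2\ge\Phi(\epsilon)$. It suffices to encode at least $\floor{mn\epsilon^2/\Phi(\epsilon)}$ bits with the stated overlap. This overlap is less than $1$, so distinct messages give distinct subspaces.

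\emph{Case 1: $n\ge mD$.} Apply Lemma~\ref{base} with $p=m$ and with $N$ the largest square not exceeding $n/(mD)$. Let $\bX(w)$ consist of the blocks $(ND)^{-1/2}\bU_\omega(w,u)$, for $(\omega,u)\in\Omega\times[N]$, placed side by side and followed by zero columns. Its rows are orthonormal. By \eqref{word} and \eqref{list},
\[
\norm{\bX(w)\bX(w')\h}=\norm{\E_u\E_\omega(f_\omega\bI)(u)}\le\epsilon .
\]
Since $N\ge n/(4mD)$, we have $cNm^2\ge cmn\epsilon^2/(8\Psi)$, which is enough by \eqref{large}.

\emph{Case 2: $n<mD$.} Let $\theta=\min\{1,\epsilon\sqrt{n/m}\}$. Then $\theta\ge\epsilon$. Since $\epsilon^2n/m<2\Psi$, we also have
\begin{equation}\label{theta}
m\theta^2\ge n\epsilon^2/(2\Psi).
\end{equation}
Choose powers of two $d$ and $r$ with
\[
8\Psi^2/\theta\le d<16\Psi^2/\theta,\qquad2n/m<r\le4n/m .
\]
Both are at least $8$, and both are at most $2^{2^s}$ by \eqref{choices}. Put
\[
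y=\frac{n}{rdB},\qquad p=\floor{y},\qquad p'=\Bigl\lceil\frac{m}{dB}\Bigr\rceil .
\]
Then $2y<m/(dB)\le4y$, so $y\ge m\theta/(64\Psi^3)$. By \eqref{theta} and \eqref{large}, $y\theta\ge8$. It follows that $2p\le p'\le6p$, and that the dimensions in Lemma~\ref{near} satisfy
\[
m\le m'\le(1+\theta/16)m,\qquad(1-\theta/8)n\le n'\le n .
\]
Keep the first $m$ rows of each matrix and append $n-n'$ zero columns. This multiplies the overlap by at most $m'/m$. Hence the overlap is at most
\[
\frac mn\cdot\frac{(1+\theta/16)^2(1+\theta/8)}{1-\theta/8}\le\frac mn(1+\theta)\le\Bigl(\sqrt{\tfrac mn}+\epsilon\Bigr)^2 .
\]
Finally, $p\ge y/2$ and \eqref{theta} give $cp^2\ge cmn\epsilon^2/(2^{15}\Psi^7)$, which is enough by \eqref{large}.

In both cases $\Psi$ and $1/\epsilon$ are at most $n$, so all steps run in polynomial time.
\end{IEEEproof}

The next theorem shows that the factor $mn\epsilon^2$ cannot be improved by more than a logarithm. It combines known embeddings into spheres \cite{CHS,BBL} with a moment argument in the style of \cite{Alon}.

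\begin{theorem}\label{upper}
Let $m\le n/2$ and $0<\epsilon\le1/60$. Every code in $G_{m,n}(\C)$ with $\delta\ge1-(\sqrt{m/n}+\epsilon)^2$ satisfies
\[
\ln|\cC|=O\bigl((mn\epsilon^2+1)\ln(1/\epsilon)\bigr).
\]
\end{theorem}
\begin{IEEEproof}
Let $\mu=m/n$ and choose one matrix $\bX$ for each codeword. If $\epsilon\ge\sqrt\mu$, regard $\bX/\sqrt m$ as a unit vector in $\R^{2mn}$. The inner products are at most $\norm{\bX\bY\h}\le2\epsilon$.

If $\epsilon<\sqrt\mu$, normalize the Hermitian matrices $\bX\h\bX-\mu\bI$ to unit vectors in $\R^{n^2}$. Their inner products are
\[
\frac{\norm{\bX\bY\h}^2-\mu}{1-\mu}\le6\epsilon\sqrt\mu .
\]
In both cases Lemma~\ref{sphere} applies with $\epsilon^2\le\eta\le1/10$ and $n_0\eta^2\le36mn\epsilon^2$.
\end{IEEEproof}

\noindent{\bf Remark\,1.} Let $\Phi_n=\Phi(n^{-1/2})$, which is $n^{o(1)}$. Theorem~\ref{main} gives $2^K$ codewords with
\[
\sqrt{1-\delta}\le\sqrt{m/n}+\sqrt{\Phi_n\lceil K/m\rceil/n},
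\]
provided that the right side is less than $1$. For $K\approx k\log n$, the CP bound \eqref{cp} is $(k-1)\sqrt{m/n}$. As an example, fix $\gamma\in(0,1)$ and let $n^\gamma\le m\le n/2$. We obtain $2^{\floor{m^{2-\gamma}}}$ codewords with overlap $(1+o(1))m/n$, which meets the orthoplex bound asymptotically. When $m$ and $k$ are both bounded, \eqref{cp} remains the better bound.

\noindent{\bf Remark\,2.} Separating real and imaginary parts, as in \cite{SM}, turns our codes into codes in $G_{2m,2n}(\R)$ with the same size and the same $\delta$. Theorem~\ref{binary} gives packings of real lines directly.

\section{Conclusion and Future Work}\label{sec:end}

We constructed explicit analog subspace codes for all $m\le n/2$ and all distances below $1-m/n$. Their rate is within a factor $\exp(O((\ln\ln(1/\epsilon))^4))$ of the best possible, for small $\epsilon$ and $n\epsilon^2\ge\Phi(\epsilon)$. The same method improves the rate of explicit balanced binary codes.

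The main open problem is to remove $\Phi$ and, beyond that, to attain the bound of \cite{BN} explicitly. Our walk pays for $s$ registers, and $s$ grows as $\epsilon\to0$, so it cannot give a constant overhead in its present form. The constants in our construction are large, and we make no claim for short lengths. We also give no efficient decoder.

\appendix

\begin{lemma}\label{exp}
(a) For every perfect square $N$, there are eight explicit permutations $\pi_i$ of $[N]$ such that every Hilbert-space-valued function $F$ on $[N]$ satisfies
\[
\norm{F-\E F}\le9\max_i\norm{F\circ\pi_i-F}.
\]
(b) For every $p$, there are at most ten explicit unitary $p\times p$ matrices $\bG_i$ such that every $\bF$ is within $25\max_i\norm{\bG_i\bF\bG_i\h-\bF}$ of a scalar matrix.
\end{lemma}
\begin{IEEEproof}
The Margulis--Gabber--Galil graph consists of eight explicit permutations whose average has norm at most $5\sqrt2/8$ on functions of mean zero \cite[Section~8]{HLW}. For odd $p$, Gross and Eisert \cite{GE} give eight explicit unitaries whose average conjugation satisfies the same bound on traceless matrices. Since $(1-5\sqrt2/8)^{-1}<9$, this proves (a). It also proves (b) for odd $p$, with the constant $9$.

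For even $p$, use the eight matrices $\bG_i\oplus1$ from dimension $p-1$, the matrix $\bI_{p-1}\oplus(-1)$, and the cyclic shift. Suppose that conjugation by each moves $\bF$ by at most $\eta$. The ninth matrix shows that $\bF$ is within $\eta/2$ of its block diagonal part. The first eight then show that $\bF$ is within $10\eta$ of a matrix $\bF'=\gamma\bI_{p-1}\oplus\gamma'$. The shift moves $\bF'$ by $\sqrt2\,\norm{\bF'-\gamma\bI}$, and also by at most $21\eta$. Hence $\norm{\bF-\gamma\bI}\le25\eta$.
\end{IEEEproof}

The next lemma is the spectral tetris construction of \cite{CFMWZ}.

\begin{lemma}\label{frame}
If $2p\le p'\le6p$, there are explicit $p'\times p$ matrices $\bT_0,\dots,\bT_7$ with $\bT_j\h\bT_j=\bI$ and $\E_j\bT_j\bT_j\h=(p/p')\bI$.
\end{lemma}
\begin{IEEEproof}
Let $\rho=p'/p$, and write $l\rho=i_l+\varphi_l$ with $i_l$ an integer and $0\le\varphi_l<1$. Define a $p'\times p$ matrix $\bT$ whose $l$th column has the following entries and is zero elsewhere:
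\begin{itemize}
\item $\sqrt{1-\varphi_{l-1}/2}$ in row $i_{l-1}+1$, and its negative in row $i_{l-1}+2$;
\item $1$ in rows $i_{l-1}+3,\dots,i_l$;
\item $\sqrt{\varphi_l/2}$ in rows $i_l+1$ and $i_l+2$, if $l<p$.
\end{itemize}
The rows are unit vectors. The columns are orthogonal, have squared length $\rho$, and are each supported on at most eight consecutive rows. Let $\bD$ be diagonal with entries $\mathrm{e}(i/8)$, $i\in[p']$, and put $\bT_j=\rho^{-1/2}\bD^j\bT$. Averaging over $j$ keeps only the entries $(i,i')$ of $\rho^{-1}\bT\bT\h$ with $i\equiv i'\pmod 8$. Those off the diagonal are zero.
\end{IEEEproof}

\begin{lemma}\label{sphere}
Suppose that $M$ unit vectors in $\R^{n_0}$ have pairwise inner products at most $\eta$, where $0<\eta\le1/10$. Then $M<\eta^{-(2j+1)}$, where $j=\lceil30n_0\eta^2\rceil$.
\end{lemma}
\begin{IEEEproof}
Suppose otherwise, and let $t$ be the inner product of two of the vectors, chosen independently and uniformly. We have $\E t^{2j+1}\ge0$, since this is the squared length of an average of tensor powers. The positive values of $t$ contribute at most $\eta^{2j+1}+1/M\le2\eta^{2j+1}$ to this mean. Therefore $\E|t|^{2j+1}\le4\eta^{2j+1}$, and so $\E t^{2j}\le4\eta^{2j}$. On the other hand, Welch's inequality \cite{Welch} gives
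\[
\E t^{2j}\ge\binom{n_0+j-1}{j}^{-1}\ge\Bigl(\frac{j}{e(n_0+j)}\Bigr)^j .
\]
These bounds are incompatible, because
\[
e\eta^2(n_0/j+1)\le e(1/30+1/100)<1/4 .
\]
\end{IEEEproof}

\end{document}
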